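\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A many-point Vojta inequality and the number of rational points on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

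\begin{abstract}
Consider the points of a curve of genus $g\geq 2$ that lie in a subgroup of rank $r$ of its Jacobian. Vojta's inequality confines their large heights to a number of dyadic intervals which is exponential in $r$. This exponential is the dominant term in the bound $10^{13}g^{8+3r/g}$ of Yu, Yuan and Zhou for the number of points. We prove that the number of intervals is $O(r\log(2r)\log(gr))$, which is optimal up to the logarithms. We deduce that the number of points is at most $Ag^{9+3r/g^2}$ for an absolute constant $A$. In genus two the base of the exponential drops to $1.321$, and it follows that the number of rational points on odd genus two curves over $\Q$ has bounded second and third moments. The main ingredient is a Vojta inequality for arbitrarily many points. To prove it, we compute intersection numbers on powers of the curve by Wick's formula, and identify them with the polynomials that Marcus, Spielman and Srivastava used to solve the Kadison--Singer problem.
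\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Rational points on curves}

Let $C$ be a smooth projective geometrically connected curve of genus $g\geq2$ over a field $\Bbbk$ of characteristic zero, with Jacobian $J$. When $\Bbbk$ is a number field, $C(\Bbbk)$ is finite by Faltings' theorem \cite{Fa83}. Mazur asked whether its size can be bounded in terms of $g$ and the rank of $J(\Bbbk)$.

\begin{definition}
We denote by $N(g,r)$ the supremum of
$$\#\{P\in C(\Bbbk) : P-\alpha\in\Gamma\}$$
over all such $\Bbbk$ and $C$, all line bundles $\alpha$ of degree one on $C$, and all subgroups $\Gamma\subset J(\Bbbk)$ with $\dim_\Q\Gamma\otimes\Q\leq r$.
\end{definition}

Dimitrov, Gao and Habegger \cite{DGH} and K\"uhne \cite{Ku} answered Mazur's question by proving $N(g,r)\leq c(g)^{1+r}$. The problem then becomes to find how $N(g,r)$ grows with $r$. The best general bound is due to Yu, Yuan and Zhou \cite{YYZ}:
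\begin{equation}\label{eq:YYZ}
N(g,r)\leq 10^{13}g^8\min\Big\{1+\frac{5}{4\sqrt g},\ 1+\frac{3\log g}{g}\Big\}^r\leq 10^{13}g^{8+3r/g}.
\end{equation}
For $g=2$ the base is about $1.884$. Alp\"oge \cite{Al} had earlier obtained the base $1.872$ for rational points of large height. He deduced that the number of rational points on odd genus two curves has bounded $p$-th moment for $p$ slightly larger than $1$.

\subsection{Gap principles and their generalization to many points}

These bounds rest on two statements about the angle between distinct points of large height, measured with the N\'eron--Tate pairing. If the two heights are close, the cosine of the angle is at most about $1/g$, by Mumford \cite{Mu}. If they are far apart, it is at most about $1/\sqrt g$, by Vojta \cite{Vo}. Sphere packing turns the first statement into a bound for the number of points in one range of heights, and the second into a bound for the number of ranges. Both are exponential in $r$. The second is much larger, and it determines the base in \eqref{eq:YYZ}. As observed in \cite{YYZ}, Vojta's two-point method cannot go below $1/\sqrt g$.

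Our goal is to determine how many ranges can really be occupied. We show that points with rapidly increasing heights are close to being linearly independent, so that the answer is $r^{1+o(1)}$. Only Mumford's angle then remains in the count.

Inequalities involving many points go back to Faltings \cite{Fa91}, whose product theorem we adapt, and were put in a general form by R\'emond \cite{Re}. We need more than $r$ points at once. R\'emond's constants are doubly exponential in the number of points, which is too large for this purpose. We obtain a polynomial separation of heights by an argument modelled on Evertse's improvement of Roth's lemma \cite{Ev}. The construction of the auxiliary section by the arithmetic Siu inequality is due to Yuan \cite{Yu25}, and its combination with admissible metrics to \cite{YYZ}. Our treatment of small points builds on \cite{LSW,YYZ}. The intersection numbers are evaluated with Wick's formula in an exterior algebra, as Abad Aldonza and Dupont \cite{AD} do for the analogous classes on products of symmetric powers of a curve.

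\subsection{Arithmetic setting}

Until the proof of Theorem \ref{thm:count}, the curve $C$ is defined over $\ov\Q$. Tensor products of line bundles are written additively. Fix a line bundle $\xi$ with $(2g-2)\xi\simeq\omega$, the canonical bundle.

The N\'eron--Tate height attached to twice the theta divisor makes $J(\ov\Q)\otimes\R$ an inner product space. For $P,Q\in C(\ov\Q)$, we write $\langle P,Q\rangle$ for the inner product of $P-\xi$ and $Q-\xi$, and $|P|^2=\langle P,P\rangle$. The natural unit of height is
$$w=\ov\omega^2>0,$$
the self-intersection of Zhang's admissible canonical bundle \cite{Zh}. Heights and arithmetic intersection numbers are divided by the degree of the field of definition. The notation $X\ll Y$ means $X\leq AY$ with $A$ an absolute constant. In particular, $A$ does not depend on $g$.

\begin{definition}
Let $V$ be a subspace of $J(\ov\Q)\otimes\R$. We denote by $C(V)$ the set of $P\in C(\ov\Q)$ such that the image of $P-\xi$ lies in $V$. An integer $k\geq0$ is an \emph{occupied scale} of $V$ if $2^kw\leq|P|^2<2^{k+1}w$ for some $P\in C(V)$.
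\end{definition}

\subsection{Main results}

Put
$$\beta(y)=\frac{(1+y)^{1+y}}{y^y},\qquad y_g=\frac12\Big(\frac{g}{\sqrt{g^2-1}}-1\Big),\qquad \beta_g=\beta(y_g).$$
Then $\beta_2<1.321$, and $\log\beta_g\sim(\log g)/(2g^2)$ as $g\to\infty$.

\begin{theorem}\label{thm:count}
There is an absolute constant $A$ such that, for all $g\geq 2$ and $r\geq0$,
$$N(g,r)\leq A\,g^{\,9+3r/g^2}.$$
Moreover, $\limsup_{r\to\infty}N(g,r)^{1/r}\leq\beta_g$ for every $g\geq2$.
\end{theorem}

The number of rational points is therefore polynomial in $g$ for ranks up to $O(g^2)$, whereas \eqref{eq:YYZ} gives this for ranks up to $O(g)$.

\begin{corollary}\label{cor:moments}
Order by height the hyperelliptic curves of genus $g$ over $\Q$ with a marked rational Weierstrass point. The average of $\#C(\Q)^p$ is bounded for $0<p<\log2/\log\beta_g$. For $g=2$, it is bounded for $0<p\leq 3.9$.
\end{corollary}

\begin{theorem}\label{thm:scales}
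A subspace $V$ of dimension at most $r$, where $r\geq 1$, has $\ll r\log(2r)\log(gr)$ occupied scales.
\end{theorem}

This is optimal up to the logarithms for every curve: choose $r$ algebraic points in $r$ different scales, and let $V$ be their span. Theorem \ref{thm:scales} follows from the next inequality.

\begin{theorem}\label{thm:vojta}
There is an absolute constant $A$ with the following property. Let $n\geq2$, and let $P_1,\dots,P_n\in C(\ov\Q)$ satisfy
$$|P_1|^2\geq Ag^3(10^4gn^2)^n\,w,\qquad |P_{i+1}|^2\geq10^3gn^2\,|P_i|^2\quad(1\leq i<n).$$
Let $U$ be the matrix with entries $\langle P_i,P_j\rangle/(|P_i||P_j|)$. Then
$$\tr\big((\Id-E)U\big)\geq\frac1{20}$$
for every orthogonal projection $E$ of $\R^n$ whose diagonal entries are less than $1/25$.
\end{theorem}

\begin{remark}
We have not computed the absolute constants, and for small ranks \eqref{eq:YYZ} remains the better bound. We do not know whether $N(g,r)$ is subexponential in $r$. By Theorem \ref{thm:scales}, this is now a question about a single scale.

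An effective height bound for rational points has recently been announced, see the statement quoted in \cite[Assumption 1]{As}. We do not use it. Such a bound must depend on the field of definition of the points, and our results do not.
\end{remark}

\subsection{Outline of the paper}

Section \ref{sec:metrics} collects the facts we need about admissible metrics, and proves a form of Mumford's inequality valid at all heights. In section \ref{sec:wick}, we attach a line bundle on $C^n$ to a symmetric matrix and estimate its intersection numbers. Section \ref{sec:siu} constructs a small section, bounds its vanishing, and proves Theorems \ref{thm:vojta} and \ref{thm:scales}. In section \ref{sec:asymptotics}, we count the points in one scale and deduce Theorem \ref{thm:count}.

\section{Important metrized line bundles}\label{sec:metrics}

\subsection{Admissible metrics on $C$ and $C\times C$}

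We work over a number field $F$ over which $C$ is semistable, and enlarge it whenever necessary. For a place $v$, the absolute value $|\cdot|_v$ extends a standard one on $\Q$, and $\epsilon_v=[F_v:\Q_v]/[F:\Q]$.

We use adelic line bundles as in \cite{YZ}. A real number $t$ also denotes the trivial bundle whose metrics at the infinite places are multiplied by $e^{-t}$. It has constant height $t$, and it is nef if $t\geq0$. Intersection numbers of nef adelic line bundles on effective cycles are nonnegative.

The bundles $\omega$ on $C$ and $\cO(\Delta)$ on $C\times C$ carry admissible metrics, for which $\cO(\Delta)|_\Delta\simeq-\omega$ is an isometry. Let $G_v=-\log\|1_\Delta\|_v$ be the Green function. Let $\ov\cP$ be the pullback to $C\times C$ of the Poincar\'e bundle with its canonical metric, with the sign chosen so that its height is $\langle P,Q\rangle$. Its underlying bundle is $\xi_1+\xi_2-\cO(\Delta)$, where indices denote pullbacks from the factors. Let $\ov T=\ov\cP|_\Delta$. This bundle is nef, has degree $2g$, and has height $|P|^2$.

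By \cite{Zh} (see also \cite[\S2]{Yu21}),
\begin{equation}\label{eq:PT}
\ov\cP=\frac{\ov\omega_1+\ov\omega_2}{2g-2}-\ov\cO(\Delta)-\frac{w}{4(g-1)^2},
\qquad \ov\omega=\frac{g-1}{g}\,\ov T+\frac{w}{4g(g-1)}.
\end{equation}
These identities hold up to bundles of degree zero on the base, which affect no height or intersection number. They give $\ov T^2=gw/(g-1)\leq2w$ and, for $P\neq Q$,
\begin{equation}\label{eq:mumford}
\langle P,Q\rangle+\sum_v\epsilon_vG_v(P,Q)=\frac{|P|^2+|Q|^2}{2g}-\frac{w}{4g(g-1)}.
\end{equation}

For finite $v$, let $\ell_v$ be the total length of the reduction graph, measured with $-\log|\cdot|_v$. For infinite $v$, let $\ell_v=\max(1,1/\mathrm{sys}_v)$, where $\mathrm{sys}_v$ is the length of the shortest closed hyperbolic geodesic. Zhang's invariants $\varphi_v$ satisfy
$$w\geq\frac{g-1}{2g+1}\sum_v\epsilon_v\varphi_v,\qquad
\varphi_v\geq\frac{\ell_v}{39}\quad(v\nmid\infty),\qquad
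\varphi_v\geq10^{-7}g^{-5/3}\ell_v\quad(v\mid\infty).$$
These are theorems of Wilms \cite{Wi}, Cinkir \cite[Thm.~2.11]{Ci} and Yu--Yuan--Zhou \cite{YYZ} respectively. We only need their consequences
\begin{equation}\label{eq:lengths}
\sum_{v\nmid\infty}\epsilon_v\ell_v\ll w,\qquad 1\leq\sum_{v\mid\infty}\epsilon_v\ell_v\ll g^{5/3}w.
\end{equation}

\subsection{Useful discs at every place}

For each $x\in C(\C_v)$ we choose a coordinate disc $D_x=\{|z|<1\}$ centred at $x$.

\paragraph{Finite places.}
The complement of the reduction graph in the Berkovich curve is a disjoint union of open unit discs. Let $D_x$ be the one containing $x$, and let $\tilde x$ be the point of the graph to which it is attached. By \cite{Zh},
$$G_v(x,y)=i_v(x,y)+g_v(\tilde x,\tilde y).$$
Here $i_v(x,y)=-\log|z(x)-z(y)|\geq0$ if the two points lie in the same disc, and $i_v(x,y)=0$ otherwise. The function $g_v$ is the Green function of the graph for a probability measure. It is therefore a positive semidefinite kernel, and $g_v(\tilde x,\tilde x)$ is at most the largest effective resistance of the graph. Hence
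\begin{equation}\label{eq:finite}
\log\|dz\|_v(x)=g_v(\tilde x,\tilde x)\leq\ell_v .
\end{equation}

\paragraph{Infinite places.}
Let $\rho(x)=\frac12\min(1,\mathrm{inj}(x))$, where $\mathrm{inj}$ is the hyperbolic injectivity radius. Choose $z$ so that the ball of centre $x$ and radius $\rho(x)$ is $\{|z|<2\}$.

Let $\zeta_1,\dots,\zeta_g$ be holomorphic forms, orthonormal for $\frac i2\int\zeta\wedge\ov{\zeta'}$, and let $\mu=\frac{i}{2g}\sum\zeta_a\wedge\ov\zeta_a$. With the normalization $dd^c\log|z|=\delta_0$, we have
$$dd^cG_v(x,\cdot)=\mu-\delta_x,\qquad \int G_v(x,\cdot)\,\mu=0.$$
The Bergman kernel of $C$ is at most that of the disc $\{|z|<2\}$. Thus
\begin{equation}\label{eq:bergman}
\sum_a|\zeta_a/dz|^2\leq\frac4{9\pi}\quad\text{on }|z|\leq1,
\end{equation}
and in particular $\mu(|z|<t)\leq t^2$ for $t\leq1$.

For $0<t\leq1$, let $\nu_{x,t}$ be the uniform probability measure on $\{|z|=t\}$. Put $\cE(\nu,\nu')=\iint G_v\,d\nu\,d\nu'$. If $\nu$ is a real linear combination of these measures and $f=\int G_v(\cdot,y)\,d\nu(y)$, then
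$$\cE(\nu,\nu)=\frac1{2\pi}\int|\nabla f|^2\geq0.$$

By Jensen's formula, a function $u$ with $dd^cu\leq\mu$ satisfies $\int u\,d\nu_{x,t}\leq u(x)+t^2/2$. Apply this in both variables to $G_v$. Apply it also to the smooth function $G_v+\log|z-z'|$, which is subharmonic in each variable and equals $\log\|dz\|_v(x)$ at the origin. We obtain
\begin{align}
\cE(\nu_{x,t},\nu_{y,t})&\leq G_v(x,y)+t^2,\label{eq:offdiag}\\
0\leq\cE(\nu_{x,t},\nu_{x,t})+\log t-\log\|dz\|_v(x)&\leq t^2.\label{eq:diag}
\end{align}

\begin{lemma}\label{lem:discs}
There are numbers $\kappa_v\geq0$, equal to $\ell_v$ at the finite places, with $\kappa:=\sum\epsilon_v\kappa_v\ll g^{8/3}w$, such that for all $x,y\in C(\C_v)$:
\begin{enumerate}
\item[(a)] $\log\|dz\|_v(x)\leq\kappa_v$;
\item[(b)] $\cP$ has an analytic frame $\sigma$ on $D_x\times D_y$ for which $\log\|\sigma\|_v$ varies by at most $\kappa_v$.
\end{enumerate}
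\end{lemma}

\begin{proof}
Let $v$ be finite. Then (a) is \eqref{eq:finite}. The formula for $G_v$ shows that $\cO(\Delta)$ has a frame of constant norm on $D_x\times D_y$. The same holds on $D_x$ for the bundles $\cO(P)$, hence for $\xi$. This proves (b).

Let $v$ be infinite. On $D_x\times D_y$, the curvature of $\ov\cP$ has the potential
$$\pi\,\mathrm{Re}\sum_a\Big(\int_0^z\zeta_a\Big)\ov{\Big(\int_0^{z'}\zeta_a\Big)}.$$
Its absolute value is at most $4/9$ by \eqref{eq:bergman}, so (b) holds as soon as $\kappa_v\geq1$.

For (a), write $\nu_x=\nu_{x,1}$ and $R(x,y)=\cE(\nu_x-\nu_y,\nu_x-\nu_y)$. By \eqref{eq:diag} and \eqref{eq:offdiag},
$$\log\|dz\|_v(x)\leq\cE(\nu_x,\nu_x)\leq R(x,y)+2G_v(x,y)+2.$$
Integrating in $y$ against $\mu$ gives $\log\|dz\|_v(x)\leq\sup R+2$. In view of \eqref{eq:lengths}, it is enough to prove $R(x,y)\ll g\ell_v$.

Take points $x=x_0,\dots,x_m=y$ along a shortest geodesic, with $x_{j+1}$ at distance $\rho(x_j)/10$ from $x_j$. The last step may be shorter. Let $B_j$ be the ball of centre $x_j$ and radius $\rho(x_j)$. The function $\rho$ is $\frac12$-Lipschitz and the geodesic is minimizing, so each point lies in a bounded number of the $B_j$. It follows that $m\ll\int_C\rho^{-2}$, the integral being taken for the hyperbolic area.

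By the collar theorem \cite[Ch.~4]{Bu}, we have $\rho\gg1$ outside at most $3g-3$ collars. This region contributes $\ll g$ to the integral. In the collar around a geodesic of length $l$, the area element is $l\cosh u\,du\,d\theta$ with $\theta\in\R/\mathbb Z$, and $\rho\gg l\cosh u$. The collar thus contributes $\ll1/l$. Hence $m\ll g\ell_v$.

Let $f$ be the potential of $\nu_x-\nu_y$. The circles supporting $\nu_{x_j}$ and $\nu_{x_{j+1}}$ lie within distance $\frac23\rho(x_j)$ of $x_j$, and their radii are comparable to $\rho(x_j)$. The trace and Poincar\'e inequalities in a disc give
$$\Big|\int f\,d\nu_{x_j}-\int f\,d\nu_{x_{j+1}}\Big|^2\ll\int_{B_j}|\nabla f|^2.$$
By Cauchy--Schwarz, $R(x,y)=\int f\,d(\nu_x-\nu_y)\ll(m\,R(x,y))^{1/2}$. Therefore $R(x,y)\ll m\ll g\ell_v$.
\end{proof}

\subsection{Mumford's inequality at all heights}

The Green functions in \eqref{eq:mumford} can be negative. The next statement shows that the loss is carried by a positive semidefinite matrix.

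\begin{proposition}\label{prop:mumford}
For every finite subset of $C(\ov\Q)$, there is a positive semidefinite matrix $(B_{PQ})$ indexed by it, with $B_{PP}\ll g^{8/3}w$, such that for $P\neq Q$
$$\langle P,Q\rangle+B_{PQ}\leq\frac{|P|^2+|Q|^2}{2g}-\frac{w}{8g^2}.$$
\end{proposition}

\begin{proof}
Take $t^2=\min(1,w/(8g^2))$ and
$$B_{PQ}=\sum_{v\nmid\infty}\epsilon_v\,g_v(\tilde P,\tilde Q)+\sum_{v\mid\infty}\epsilon_v\,\cE(\nu_{P,t},\nu_{Q,t}).$$
Each summand is positive semidefinite. By \eqref{eq:offdiag} and $i_v\geq0$, we have $B_{PQ}\leq\sum\epsilon_vG_v(P,Q)+t^2$. The inequality then follows from \eqref{eq:mumford}.

By \eqref{eq:finite}, \eqref{eq:diag} and lemma \ref{lem:discs}, we have $B_{PP}\leq\kappa+1+\log(1/t)$. Finally $1+\log(1/t)\ll g\ll g^{8/3}w$ by \eqref{eq:lengths}.
\end{proof}

\section{The top intersection number of $L_K$}\label{sec:wick}

Let $X=C^n$. Let $\ov\cP_{ij}$ be the pullback of $\ov\cP$ by the coordinates $i$ and $j$, so that $\ov\cP_{ii}=\ov T_i$. To a rational symmetric matrix $K$ of size $n$ we attach the adelic $\Q$-line bundle
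$$\ov L_K=\sum_{i,j}K_{ij}\ov\cP_{ij},\qquad\text{of height}\quad\sum_{i,j}K_{ij}\langle P_i,P_j\rangle.$$

If $K=aa^T$ with $a\in\mathbb Z^n$, this is the pullback of twice the canonically metrized theta bundle by the map $\sum a_i(P_i-\xi)$. A rational positive semidefinite matrix is a nonnegative rational combination of such matrices. Hence $\ov L_K$ is nef whenever $K$ is positive semidefinite.

For $I\subset[n]=\{1,\dots,n\}$, let $K_I$ be the corresponding principal submatrix, with $\det K_\emptyset=1$. The following computation is of the same kind as those in \cite[\S4]{AD}.

\begin{lemma}\label{lem:wick}
We have
$$L_K^n=2^nn!\sum_{I_1\sqcup\dots\sqcup I_g=[n]}\ \prod_{a=1}^g\det K_{I_a},$$
where the parts are ordered and may be empty.
\end{lemma}

\begin{proof}
Let $\alpha^a,\beta^a$, for $1\leq a\leq g$, be a symplectic basis of $H^1(C,\mathbb Z)$. Let $\alpha_i^a,\beta_i^a$ be the pullbacks from the $i$-th factor. Then $c_1(\cP_{ij})=\sum_a(\alpha_i^a\beta_j^a+\alpha_j^a\beta_i^a)$, and so
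$$e^{c_1(L_K)/2}=\prod_{a=1}^g\exp\Big(\sum_{i,j}K_{ij}\alpha_i^a\beta_j^a\Big).$$
Expand this in the exterior algebra on these generators. Up to reordering, the only monomials with nonzero integral over $X$ are the products $\prod_i\alpha_i^{a(i)}\beta_i^{a(i)}$, and each has integral $1$. By Wick's formula, the coefficient of $\prod_{i\in I}\alpha_i^a\beta_i^a$ in the $a$-th exponential is $\det K_I$. Summing over the maps $i\mapsto a(i)$ gives the result.
\end{proof}

We use the following theorem of Marcus, Spielman and Srivastava \cite[Thm.~4.1, Cor.~4.4, Thm.~5.1]{MSS}. Let $v_1,\dots,v_n$ be independent finitely supported random vectors, with $\sum\mathbb E\,v_iv_i^*=\Id$ and $\mathbb E\|v_i\|^2\leq\varepsilon$. Then all roots of $\mathbb E\det(x\,\Id-\sum v_iv_i^*)$ are real and at most $(1+\sqrt\varepsilon)^2$.

\begin{proposition}\label{prop:positivity}
Let $E$ be a rational orthogonal projection with diagonal entries at most $1/25$. Let $S=\mathrm{diag}(s_1,\dots,s_n)$ with $s_i$ positive rational numbers. Put $L=L_{S(\Id-E)S}$ and $L_0=L_{S^2}$. Then
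$$L^n\geq6^{-n}L_0^n,\qquad L^{n-1}L_0\leq6L^n.$$
\end{proposition}

\begin{proof}
Lemma \ref{lem:wick} gives $L_0^n=n!(2g)^n\prod s_i^2$ and $(L-tL_0)^n=L_0^n\,p(1-t)$, where
$$p(x)=\mathbb E\prod_{a=1}^g\det(x\,\Id-E_{I_a}).$$
Here each $i$ is placed independently in a uniformly random part $I_{a(i)}$.

The case $E=0$ is clear, so let $E$ have rank $m\geq1$. Write $E_{ij}=u_i\cdot u_j$ with $u_i\in\R^m$ and $\sum u_iu_i^T=\Id$. Set $v_i=\sqrt g\,u_i\otimes e_{a(i)}\in\R^m\otimes\R^g$. Then $\sum\mathbb E\,v_iv_i^T=\Id$ and $\|v_i\|^2\leq g/25$. Moreover
$$\prod_a\det(x\,\Id-E_{I_a})=x^{n-gm}\det\Big(x\,\Id-\frac1g\sum_iv_iv_i^T\Big).$$
The roots of the monic polynomial $p$ are therefore real and at most $(g^{-1/2}+1/5)^2$. Since $g\geq2$, this is less than $5/6$.

Thus $(L-tL_0)^n=L_0^n\prod_{j=1}^n(t_j-t)$ with all $t_j\geq1/6$. The value at $t=0$ gives the first inequality. The derivative at $t=0$ gives $nL^{n-1}L_0=L^n\sum1/t_j\leq6nL^n$.
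\end{proof}

\section{Applying the arithmetic Siu inequality}\label{sec:siu}

Let $P=(P_1,\dots,P_n)$ and $E$ be as in Theorem \ref{thm:vojta}, with $A$ so large that $w+\kappa\leq Ag^3w$. Rational subspaces are dense in the Grassmannian, so we may assume that $E$ is rational.

Choose positive rational numbers $s_i$ and $H$, and put $d_i=s_i^2$, in such a way that
\begin{equation}\label{eq:weights}
H\leq d_i|P_i|^2\leq2H\qquad(1\leq i\leq n).
\end{equation}
We are free to multiply all $s_i$ by a positive integer and $H$ by its square. With $L$ and $L_0$ as in proposition \ref{prop:positivity}, put
$$\ov\cL=\ov L-\frac{1}{12n}\ov L_0,\qquad d=\sum_id_i,\qquad \tau=2\cdot6^n(w+\kappa)d,\qquad \ov M=2\ov L_0+\tau.$$
We have $d\leq2nH/|P_1|^2$, and $8n(0.24)^n<1$ for $n\geq2$. The hypotheses of Theorem \ref{thm:vojta} therefore give
\begin{equation}\label{eq:gaps}
\frac{d_i}{d_{i+1}}\geq500gn^2,\qquad 2\tau\,(400gn^2)^n<H.
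\end{equation}

\subsection{A small section and its derivatives}

Yuan's arithmetic Siu inequality \cite[Thm.~2.2]{Yu08}, \cite[Thm.~5.2.2]{YZ} has the following consequence. Let $\ov N_1,\ov N_2$ be nef adelic $\Q$-line bundles on a projective variety of dimension $n$ over a number field. If $\ov N_1^{n+1}>(n+1)\ov N_1^n\ov N_2$, then some positive multiple of $\ov N_1-\ov N_2$ has a nonzero section of norm at most $1$ at every place.

\begin{lemma}\label{lem:section}
After rescaling the $s_i$, the matrix defining $\cL$ is integral, and $\cL$ has a nonzero section $\psi$ with
$$\sum_v\epsilon_v\log\sup\|\psi\|_v\leq6^nwd.$$
\end{lemma}

\begin{proof}
Let $t=6^nwd$, $\ov N_1=\ov L+t$ and $\ov N_2=\ov L_0/(12n)$. Both $\ov L$ and $\ov L_0-\ov L=\ov L_{SES}$ are nef. Hence $\ov L^{n+1}\geq0$ and
$$\ov L^n\ov L_0\leq\ov L_0^{n+1}=(n+1)\frac{\ov T^2}{4g}\,d\,L_0^n\leq n\,wd\,L_0^n.$$
Using proposition \ref{prop:positivity}, we get
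\begin{align*}
\frac{\ov N_1^{n+1}}{n+1}-\ov N_1^n\ov N_2
&\geq tL^n-\frac1{12n}\big(\ov L^n\ov L_0+nt\,L^{n-1}L_0\big)\\
&\geq\frac t2L^n-\frac{wd}{12}L_0^n>0.
\end{align*}
So a multiple of $\ov\cL+t$ has a nonzero section of norm at most $1$. By taking a power, we may assume that the multiple is the square of a sufficiently divisible integer. We absorb this integer in the $s_i$.
\end{proof}

Near a point $x\in X$, trivialize $\cL$ and choose an \'etale coordinate $t_i$ on each factor. Write $\partial^k=\prod_i\frac1{k_i!}(\partial/\partial t_i)^{k_i}$. The \emph{index} of $\psi$ at $x$ is the least value of $\sum k_i/d_i$ for which $\partial^k\psi(x)\neq0$. It does not depend on the choices. The index along an irreducible subvariety $W$ is the minimum of the index on $W$, which is attained on a dense open set. We use the same terms for local functions.

Suppose that $k$ realizes the index along $W$. All derivatives of smaller weight vanish on $W$. By the Leibniz and chain rules, $\partial^k\psi$ therefore defines a nonzero global section $\psi_W$ of $\cL+\sum k_i\omega_i$ on $W$.

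\begin{lemma}\label{lem:derivative}
Assume that the index along $W$ is at most $1$. Then
\begin{equation}\label{eq:sup}
\sum_v\epsilon_v\log\sup\|\psi_W\|_v\leq\tau-wd.
\end{equation}
If $a=\dim W\geq1$ and $\ov N_1,\dots,\ov N_a$ are nef, then
\begin{equation}\label{eq:bezout}
(\ov N_1\cdots\ov N_a\mid\operatorname{div}\psi_W)\leq(\ov N_1\cdots\ov N_a\,\ov M\mid W).
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in W(\C_v)$. The entries of the matrix defining $\cL$ are at most $s_is_j$ in absolute value, and $\sum_{i,j}s_is_j\leq nd$. By lemma \ref{lem:discs}(b), $\cL$ has a frame on $\prod D_{x_i}$ whose logarithmic norm varies by at most $nd\kappa_v$. Apply Cauchy's inequality to $\psi$ in this frame. With lemma \ref{lem:discs}(a), we get
$$\log\|\psi_W(x)\|_v\leq\log\sup\|\psi\|_v+nd\kappa_v+\kappa_v\sum k_i.$$
Since $k_i\leq d_i$, the left side of \eqref{eq:sup} is at most $6^nwd+(n+1)\kappa d\leq\tau-wd$.

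By \eqref{eq:sup} and the induction formula for heights \cite{CT}, inequality \eqref{eq:bezout} holds with $\ov\cL+\sum k_i\ov\omega_i+\tau-wd$ in place of $\ov M$. The bundle $\ov L_0-\ov\cL$ is nef. By \eqref{eq:PT}, so is $\ov L_0+wd-\sum k_i\ov\omega_i$. Adding these two bundles gives $\ov M$.
\end{proof}

\subsection{Bounding the index through the product theorem}

We follow the proof of Faltings' product theorem \cite{Fa91,Ev}. We work directly on $C^n$, because a projection to $(\mathbb P^1)^n$ would cost a factor exponential in $n$.

\begin{proposition}\label{prop:index}
The index of $\psi$ at $P$ is at most $1/100$.
\end{proposition}

\begin{proof}
Suppose not, and put $\delta=1/(100n)$. For $0\leq l\leq n$, the locus $X_l$ where the index exceeds $l\delta$ is a proper closed subset containing $P$. Choose irreducible components $Z_l$ of $X_l$ with $P\in Z_n\subset\dots\subset Z_0$. Their dimensions lie between $0$ and $n-1$, so $Z_l=Z_{l+1}$ for some $l$. Call this variety $Z$, and let $c\geq1$ be its codimension.

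The index along $Z$ exceeds $(l+1)\delta$. Along any irreducible $W\supsetneq Z$, it is at most $l\delta$. We call $I\subset[n]$ a \emph{basis} if $|I|=n-c$ and the projection $Z\to C^I$ is surjective.

\medskip\noindent\emph{Step 1: a multiplicity estimate.}
Let $R=\cO_{X,Z}$. Let $\mathfrak a\subset R$ be the ideal of functions of index at least $\delta$ along $Z$. It is primary to the maximal ideal. We claim that its Samuel multiplicity satisfies
\begin{equation}\label{eq:mult}
e(\mathfrak a,R)\geq\delta^c\prod_{i\notin I}d_i\qquad\text{for every basis }I.
\end{equation}

The residue field of $R$ is a finite separable extension of the function field of $C^I$. So the completion of $R$ has a coefficient field containing that function field, and this coefficient field is killed by $\partial/\partial t_i$ for $i\notin I$. For such $i$, let $y_i$ be $t_i$ minus its residue in the coefficient field. The completion is the power series ring in these $c$ variables, and $\partial/\partial y_i=\partial/\partial t_i$.

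Elements of $\mathfrak a^m$ therefore involve only monomials $y^k$ with $\sum k_i/d_i\geq m\delta$. The number of other monomials is at least the volume $(m\delta)^c\prod_{i\notin I}d_i/c!$ of the corresponding simplex. This proves \eqref{eq:mult}.

\medskip\noindent\emph{Step 2: cutting down to $Z$.}
We define effective cycles $Y_0=X,Y_1,\dots,Y_c$, where $Y_j$ has codimension $j$ and all its components contain $Z$. If $j<c$ and $Y_j=\sum m_WW$, let $Y_{j+1}$ be the part of $\sum m_W\operatorname{div}\psi_W$ whose components contain $Z$. Then $Y_c=bZ$ for some integer $b$.

Near $P$, the section $\psi_W$ is the restriction of a derivative $f$ of $\psi$ of weight at most $l\delta$. So $f\in\mathfrak a$, and $f$ is nonzero on $W$. By \cite[Thm.~14.9]{Ma},
$$e(\mathfrak a,\cO_{W,Z}/f)\geq e(\mathfrak a,\cO_{W,Z}).$$
By the associativity formula \cite[Thm.~14.7]{Ma}, the sum $\sum m_W\,e(\mathfrak a,\cO_{W,Z})$ does not decrease with $j$. Hence $b\geq e(\mathfrak a,R)$.

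On the other hand, applying \eqref{eq:bezout} at each step gives
\begin{equation}\label{eq:cycle}
b\,(\ov N_0\cdots\ov N_{n-c}\mid Z)\leq\ov N_0\cdots\ov N_{n-c}\,\ov M^c
\end{equation}
for all nef $\ov N_0,\dots,\ov N_{n-c}$. For a basis $I$, write $\ov T_I=\prod_{i\in I}\ov T_i$, and note that $T_I\cdot Z\geq(2g)^{n-c}$.

\medskip\noindent\emph{Step 3: some coordinate is constant on $Z$.}
In \eqref{eq:cycle}, take for $\ov N_0$ the constant $1$, and for the other bundles the $\ov T_i$ with $i\in I$. The right side is $2^cc!(2g)^n\prod_{i\notin I}d_i$. Thus $b\leq(4gn)^c\prod_{i\notin I}d_i$. Combining this with \eqref{eq:mult} for a second basis $I'$, we get
\begin{equation}\label{eq:twobases}
\prod_{i\in I}d_i\Big/\prod_{i\in I'}d_i\leq(400gn^2)^c.
\end{equation}

Choose $I$ greedily starting from the index $1$, and $I'$ greedily starting from the index $n$. The left side of \eqref{eq:twobases} is then $\prod_{j=1}^{n-1}(d_j/d_{j+1})^{e_j}$, where
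$$e_j=\dim\mathrm{pr}_{\{1,\dots,j\}}Z+\dim\mathrm{pr}_{\{j+1,\dots,n\}}Z-\dim Z\geq0.$$
If $e_j=0$, then $Z$ is the product of these two projections.

Suppose that no coordinate is constant on $Z$. Then $Z$ splits into at most $\dim Z$ factors, so $e_j$ vanishes for at most $n-c-1$ values of $j$. Hence $\sum e_j\geq c$. By \eqref{eq:gaps}, the left side of \eqref{eq:twobases} is at least $(500gn^2)^c$, a contradiction.

\medskip\noindent\emph{Step 4: the height of that coordinate.}
Let the $i$-th coordinate be constant on $Z$. Its value is $P_i$. Take any basis $I$, so that $i\notin I$, and apply \eqref{eq:cycle} to $\ov T_i\ov T_I$. The left side is
$$b\,|P_i|^2\,(T_I\cdot Z)\geq\delta^c(2g)^{n-c}|P_i|^2\prod_{j\notin I}d_j.$$
The right side is $\ov T_i\ov T_I(2\ov L_0)^c+c\tau\,T_iT_I(2L_0)^{c-1}$. A monomial of degree $n+1$ in the $\ov T_j$ vanishes unless every index occurs, and then it equals $(2g)^{n-1}\ov T^2$. So the right side is at most
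$$2^cc!(2g)^n\,\frac{\ov T^2d+\tau}{d_i}\prod_{j\notin I}d_j.$$
Since $\ov T^2d\leq\tau$, we conclude that $H\leq d_i|P_i|^2\leq2\tau(400gn^2)^c$. This contradicts \eqref{eq:gaps}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vojta}]
Apply lemma \ref{lem:derivative} to $W=\{P\}$. By the product formula and \eqref{eq:sup},
$$h_{\ov\cL}(P)+\sum k_i\,h_{\ov\omega}(P_i)\geq wd-\tau.$$
We have $h_{\ov\omega}(P_i)\leq|P_i|^2+w$ by \eqref{eq:PT}. Proposition \ref{prop:index} and \eqref{eq:weights} give $\sum k_i|P_i|^2\leq2H/100$, and \eqref{eq:gaps} gives $\tau\leq H/100$. Hence $h_{\ov\cL}(P)\geq-3H/100$, and
$$\sum_{i,j}(\Id-E)_{ij}\,s_is_j\langle P_i,P_j\rangle
=h_{\ov\cL}(P)+\frac1{12n}\sum_id_i|P_i|^2\geq\frac H{12}-\frac{3H}{100}>\frac H{20}.$$
Divide by $H$ and let each $s_i/\sqrt H$ decrease to $1/|P_i|$.
\end{proof}

\subsection{The number of occupied scales}

The next lemma finds a suitable projection $E$ inside any long list of vectors. Its proof is a determinant argument familiar from the study of ridge leverage scores, see for instance \cite{CMP}.

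\begin{lemma}\label{lem:peeling}
Let $m=\lceil1000\,r\log(r+1)\rceil$, and let $x_1,\dots,x_m$ be unit vectors in $\R^r$. There is a sublist of length $n\geq2$, with Gram matrix $U$, and an orthogonal projection $E$ of $\R^n$ with diagonal entries less than $1/25$, such that $\tr((\Id-E)U)\leq1/25$.
\end{lemma}

\begin{proof}
Put $\eta=1/(25r)$. For $I\subset[m]$, let $Q_I=\eta\,\Id+\sum_{i\in I}x_ix_i^T$. For $i\in I$ we have
$$\det Q_{I\setminus\{i\}}=(1-x_i^TQ_I^{-1}x_i)\det Q_I.$$
Start from $I=[m]$, and remove an index with $x_i^TQ_I^{-1}x_i\geq1/50$ as long as there is one. If every index were removed, we would have $\eta^r\leq e^{-m/50}(\eta+m)^r$. This would give
$$m\leq50r\log(1+25rm)\leq50r\log\big(25000(r+1)^3\big)<900\,r\log(r+1),$$
which is false. So the process stops at a nonempty set $I$. It is not a singleton, because $1/(1+\eta)>1/50$.

Let $U$ be the Gram matrix of the remaining vectors. The diagonal entries of $U(U+\eta\,\Id)^{-1}$ are the numbers $x_i^TQ_I^{-1}x_i<1/50$. Let $E$ be the spectral projection of $U$ for the interval $[\eta,\infty)$. Then $2U(U+\eta\,\Id)^{-1}-E$ is positive semidefinite, so $E_{ii}<1/25$. Finally $U$ has rank at most $r$, so $\tr((\Id-E)U)\leq r\eta=1/25$.
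\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scales}]
Let $m$ be as in lemma \ref{lem:peeling}. Suppose that $P_1,\dots,P_m\in C(V)$ satisfy
$$|P_1|^2\geq Ag^3(10^4gm^2)^mw,\qquad|P_{i+1}|^2\geq10^3gm^2|P_i|^2.$$
Every sublist of length at least two then satisfies the hypotheses of Theorem \ref{thm:vojta}. This contradicts lemma \ref{lem:peeling}, applied to the normalized vectors.

There are $\ll m\log(gm)$ scales that begin below the threshold for $|P_1|^2$. List the other occupied scales in increasing order, and pick a point in every $q$-th one, where $q=1+\lceil\log_2(10^3gm^2)\rceil$. By the above, fewer than $m$ points are picked. The number of occupied scales is thus $\ll m\log(gm)\ll r\log(2r)\log(gr)$.
\end{proof}

\section{Asymptotics for large rank}\label{sec:asymptotics}

It remains to count the points in one scale. We use the linear programming bound of Kabatiansky and Levenshtein \cite{KL}, in the spectral form of Barg and Nogin \cite{BN}. What we need to check is that it tolerates the matrix $B$ of proposition \ref{prop:mumford}.

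Let $r\geq4$. Let $q_0,q_1,\dots$ be the Gegenbauer polynomials with positive leading coefficients, orthonormal for the law of one coordinate on the unit sphere of $\R^r$. We recall three standard facts.
\begin{itemize}
\item A polynomial $p$ defines a positive semidefinite kernel $p(x\cdot y)$ on the sphere if and only if its coefficients in the basis $(q_k)$ are nonnegative.
\item The number $q_k(1)^2$ is the dimension of the space of spherical harmonics of degree $k$.
\item We have $tq_k=a_{k+1}q_{k+1}+a_kq_{k-1}$, where $a_0=0$ and, for $k\geq1$,
$$a_k^2=\frac{k(k+r-3)}{(2k+r-4)(2k+r-2)}.$$
\end{itemize}
The function $\phi(y)=\sqrt{y(1+y)}/(1+2y)$ is increasing. It satisfies $a_k\geq\phi(k/r)$ and $2\phi(y_g)=1/g$. Let $\lambda_m$ be the largest eigenvalue of the symmetric tridiagonal matrix with zero diagonal and off-diagonal entries $a_1,\dots,a_m$.

\begin{lemma}\label{lem:LP}
Let $x_1,\dots,x_n$ be unit vectors in $\R^r$, and let $B$ be a positive semidefinite matrix with $B_{ii}\leq D$. Assume that $x_i\cdot x_j+B_{ij}\leq s$ for $i\neq j$, where $0\leq s<\lambda_m$. Then
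$$n\leq\frac{1+D}{\lambda_m-s}\binom{r+m}{m}.$$
\end{lemma}

\begin{proof}
Let $(c_0,\dots,c_m)$ be a unit eigenvector for $\lambda_m$ with nonnegative entries, and put $p=\sum c_kq_k$. Then $(t-\lambda_m)p=c_ma_{m+1}q_{m+1}$. By Schur's product theorem, $p^2$ and $(t-\lambda_m)p^2$ define positive semidefinite kernels. So does $p^2-1$, because the coefficient of $q_0$ in $p^2$ is $\sum c_k^2=1$.

Write $t_{ij}=x_i\cdot x_j$. Schur's theorem also gives $\sum B_{ij}p(t_{ij})^2\geq0$. Therefore
\begin{align*}
(\lambda_m-s)n^2&\leq(\lambda_m-s)\sum_{i,j}p(t_{ij})^2\\
&\leq\sum_{i,j}(t_{ij}+B_{ij}-s)\,p(t_{ij})^2\leq n(1+D)\,p(1)^2.
\end{align*}
Finally $p(1)^2\leq\sum_{k\leq m}q_k(1)^2\leq\binom{r+m}m$.
\end{proof}

\begin{proposition}\label{prop:count}
Let $\dim V\leq r$ with $r\geq4$. Let $0<\eta\leq1$ and $m\geq1$ be such that $s:=\cosh(\eta)/g<\lambda_m$. Then
$$\#C(V)\ll g^{14/3}+\frac{g^{11/3}\,r\log r\,\log(gr)}{\eta\,(\lambda_m-s)}\binom{r+m}m.$$
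\end{proposition}

\begin{proof}
Take $n$ distinct points with $|P|^2<w/(16g)$. By proposition \ref{prop:mumford}, the positive semidefinite matrix $(\langle P,Q\rangle+B_{PQ})$ has diagonal entries $\ll g^{8/3}w$, and off-diagonal entries at most $-w/(16g^2)$. The sum of its entries is nonnegative, so $n\ll g^{14/3}$.

By Theorem \ref{thm:scales}, the heights of the other points of $C(V)$ lie in $\ll r\log r\log(gr)$ dyadic intervals. This includes the $\ll\log g$ intervals between $w/(16g)$ and $w$. Cut each interval into $\lceil1/\eta\rceil$ pieces on which $\log|P|$ varies by at most $\eta$.

For a finite set of points in one piece, divide the inequality of proposition \ref{prop:mumford} by $|P||Q|$. The right side is then at most $s$. So lemma \ref{lem:LP} applies with the matrix $B_{PQ}/(|P||Q|)$, whose diagonal entries are $\ll g^{11/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
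Take finitely many distinct points $P\in C(\Bbbk)$ with $P-\alpha\in\Gamma$. The curve, the bundle $\alpha$ and these points are defined over a finitely generated $\Q$-algebra. Specialize at a closed point where the curve is smooth and the points remain distinct. The rank of the group generated by the $P-\alpha$ does not increase. The specialized points therefore lie in $C(V)$, where $V$ is spanned by this group and $\alpha-\xi$, and has dimension at most $r+1$.

Replacing $r$ by $r+4$ affects neither assertion. It thus suffices to prove them for the bound of proposition \ref{prop:count}.

\medskip\noindent\emph{Fixed genus.}
Fix $y>y_g$ and take $m=\lceil yr\rceil$. Test the tridiagonal matrix on the vector whose last $\lfloor\sqrt m\rfloor$ coordinates are $1$ and whose other coordinates are $0$. This gives
$$\liminf_{r\to\infty}\lambda_m\geq2\phi(y)>1/g.$$
For a small fixed $\eta$, the difference $\lambda_m-s$ is then bounded away from zero for large $r$. By Stirling's formula, $\binom{r+m}m^{1/r}\to\beta(y)$. Letting $y$ decrease to $y_g$ proves the second assertion.

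\medskip\noindent\emph{Large genus.}
Take $\eta=1/10$ and $m=\lceil1.1\,r/g^2\rceil$. For $g$ larger than an absolute constant $g_0$, we have
$$\lambda_m\geq a_m\geq\phi(1.1/g^2)\geq\frac{1.04}g,\qquad s\leq\frac{1.01}g,$$
and
$$\binom{r+m}m\leq\Big(\frac{e(r+m)}m\Big)^m\leq(3g^2)^m\ll g^{2+2.5\,r/g^2}.$$
Moreover
$$r\log r\,\log(gr)\ll g^{2.3}(r/g^2)^{1.1}\ll g^{7/3+0.5\,r/g^2}.$$
Proposition \ref{prop:count} now gives $\#C(V)\ll g^{9+3r/g^2}$.

\medskip\noindent\emph{The remaining genera.}
We have $y_g\leq1/(3g^2)$. The function $\beta$ is increasing, and $\log\beta(y)\leq y(1+y-\log y)$. Hence
$$\log\beta_g\leq\frac{13/12+\log3+2\log g}{3g^2}<\frac{2\log g}{g^2}.$$
For each of the finitely many $g\leq g_0$, the first assertion therefore follows from the second, since $N(g,r)$ is nondecreasing in $r$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:moments}]
Let $r$ be the rank of $J(\Q)$, and let $\ell$ be a prime with $\beta_g^p<\ell$. By Theorem \ref{thm:count}, $\#C(\Q)^p$ is at most a constant depending on $g$, $p$ and $\ell$, times $\ell^r\leq\#\mathrm{Sel}_\ell(J)$. The average size of $\mathrm{Sel}_2(J)$ is $3$ by Bhargava and Gross \cite{BG}. For $g=2$, the average size of $\mathrm{Sel}_3(J)$ is $4$ by Romano and Thorne \cite{RT}, and $\log3/\log\beta_2>3.9$.
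\end{proof}

\paragraph{Some examples.}
The table compares the two bases in small genus, rounded up. Its last column gives moments that are bounded by corollary \ref{cor:moments}.
\begin{center}
\begin{tabular}{c|c|c|c}
$g$ & base in \eqref{eq:YYZ} & $\beta_g$ & bounded moments\\\hline
$2$ & $1.884$ & $1.321$ & $p\leq3.9$\\
$3$ & $1.722$ & $1.147$ & $p\leq5$\\
$4$ & $1.625$ & $1.088$ & $p\leq8$
\end{tabular}
\end{center}

\end{document}
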